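\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\def\BC{{\mathbb{C}}}
\def\BF{{\mathbb{F}}}
\def\BZ{{\mathbb{Z}}}
\def\CE{{\mathcal{E}}}
\def\CF{{\mathcal{F}}}
\def\CH{{\mathcal{H}}}
\def\CI{{\mathcal{I}}}
\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CO{{\mathcal{O}}}
\def\CT{{\mathcal{T}}}
\def\CU{{\mathcal{U}}}
\def\CV{{\mathcal{V}}}
\def\fZ{{\mathfrak{Z}}}
\def\one{\boldsymbol{1}}
\def\bA{\mathbf{A}}
\def\be{\mathbf{e}}
\def\ep{\varepsilon}
\def\vs{\varsigma}
\def\vac{|0\rangle}
\def\hw{\widehat{\wedge}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Sheaves on a K3 surface as a twisted Fock space}
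\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a K3 surface, any rank $r$ and any degree prime to $r$, we identify the topological $K$--theory of the moduli spaces of stable sheaves with a twisted Fock space, irreducible over a vertex algebra of central charge $24r$. The Hecke operators, the universal sheaf and the Ext operator all become explicit vertex operators, which gives the AGT correspondence for K3 surfaces in closed form.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $S$ be a complex projective K3 surface with an ample divisor $H$. Choose $r \geq 1$ and $c_1 \in \mathrm{Pic}(S)$ such that:
\begin{equation}
\label{eqn:coprime}
\gcd(r, c_1 \cdot H) = 1
\end{equation}
and let $\CM_d$ be the moduli space of stable sheaves with these invariants and $c_2 = d$. By \cite{Mu, Y}, it is non-empty precisely when the integer:
$$
N_d = rd - \tfrac {r-1}2 c_1^2 - r^2 + 1
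$$
is non-negative, and it is then a smooth projective variety of dimension $2N_d$. We write $K$ for topological $K$--theory, use complex coefficients throughout, and put $K(\CM) = \bigoplus_d K(\CM_d)$. The symbol $\CU \in K(\CM_d \times S)$ stands for a universal sheaf times the power $-\frac 1r$ of its determinant, a class which involves no choices. \\

\noindent For $r = 1$ the moduli spaces are the Hilbert schemes $S^{[N]}$. Nakajima and Grojnowski (\cite{Nak, G}) explained an observation of Vafa and Witten (\cite{VW}) by showing that:
$$
\BF = \bigoplus_{N=0}^\infty \BF^N, \qquad \BF^N = H^*(S^{[N]})
$$
is the Fock space of a Heisenberg algebra. The Chern character of the universal sheaf (\cite{L, LQW 2}) and the Ext operator (\cite{CO}) are given by vertex operators on $\BF$. For the affine plane, \cite{CNO} proved the analogous statements in $K$--theory. \\

\noindent Much less has been known for $r>1$. The Heisenberg algebra still acts (\cite{Ba}), but not irreducibly. Negu\c{t} constructed an action of the elliptic Hall algebra by Hecke operators (\cite{Hecke}, see also \cite{MMSV} in cohomology):
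$$
P_{n,m} : K(\CM) \rightarrow K(\CM \times S), \qquad (n,m) \in \BZ^2 \backslash (0,0)
$$
He showed in \cite{Univ} that the operator $\Gamma_S$ defined by the universal sheaf intertwines half of this algebra, and he computed commutation relations for the Ext operator in \cite{AGT}. These results do not identify the module $K(\CM)$, and they give no formula for either operator. The expectation in \cite{W} is that the AGT correspondence on a projective surface requires a larger algebra, in the spirit of the vertex algebras of \cite{FG}. We solve these problems for K3 surfaces in every rank. \\

\noindent To state the results, let $\vs(x) = e^{x/2} - e^{-x/2}$ and let $\pm \ep$ be the Chern roots of $S$. Thus $\ep^2 = -c_2(S)$ and $\td_S = \ep^2/\vs(\ep)^2$. We assemble the Nakajima operators $a_k(\gamma)$ into $H^*(S)$--linear operators $a_k$ on $\BF \otimes H^*(S)$, with $a_k(\gamma) = \int_S a_k \gamma$, and define:
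\begin{equation}
\label{eqn:w}
\sum_{n \in \BZ} \frac {W_n(s)}{z^n} = \frac {\ep}{\vs(s\ep)} \exp \left[ \sum_{k=1}^\infty \frac {\vs(ks\ep)}{k\ep} a_{-k} z^k \right] \exp \left[ \sum_{k=1}^\infty \frac {\vs(ks\ep)}{k\ep} a_{k} z^{-k} \right]
\end{equation}
On any vector, $W_n(s)$ is a polynomial in $s$, apart from a simple pole at $s=0$ when $n=0$. The integers $N_d$ fill up one residue class modulo $r$. Write $\BF_\CM = \bigoplus_d \BF^{N_d}$, and let $\pr_\CM$ be the projection onto these degrees. \\

\begin{theorem}
\label{thm:hecke}
There is a canonical isomorphism $\Theta : K(\CM) \xrightarrow{\sim} \BF_\CM$ with the following property. Extend it to $K(\CM \times S) = K(\CM) \otimes K(S)$ by applying $\ch \circ\, \psi^r$ to the second factor, where $\psi^r$ is the Adams operation. Then:
\begin{equation}
\label{eqn:hecke}
\Theta P_{n,m} \Theta^{-1} = (-1)^{rn} \, \frac {\vs(r g \ep)}{\ep} \, W_{rn}\left(m + \frac {rn}2 \right)
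\end{equation}
for all $(n,m) \neq (0,0)$, where $g = \gcd(n,m)$. \\
\end{theorem}

\noindent So the rank $r$ module arises from the rank $1$ module by passing to the sublattice $r\BZ \times \BZ$. The oscillator $a_{-1}$ adds $\frac 1r$ of an instanton, and this fact points to the larger algebra. Let $\CH$ be the Heisenberg vertex algebra of $H^*(S)$ with the form $-\int_S \gamma \gamma'$. The \underline{symmetric orbifold} $\CV_r = (\CH^{\otimes r})^{\mathfrak{S}(r)}$ has central charge $24r$. \\

\begin{theorem}
\label{thm:voa}
The vertex algebra $\CV_r$ acts irreducibly on $K(\CM)$. All K\"unneth components of the operators $P_{n,m}$ are locally finite sums of its modes, and the Virasoro element $L_0$ acts on $K(\CM_d)$ by the instanton number $d - \frac {r-1}{2r} c_1^2$. \\
\end{theorem}

\noindent We turn to the universal sheaf. Let $\Lambda_S$ be the free commutative algebra on symbols $p_k(\gamma)$, for $k>0$, which are linear in $\gamma \in K(S)$. In topological $K$--theory, the operator of \cite{Univ} is the ring homomorphism:
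$$
\Gamma_S : \Lambda_S \rightarrow \prod_d K(\CM_d), \qquad p_k(\gamma) \mapsto \pi_*(\psi^k(\CU) \otimes \gamma)
$$
where $\pi$ always denotes the projection along $S$. Let $\nabla$ be the operator on $\BF$ of multiplication by $\ch(\det \CO^{[N]})$. Define two exponentials, and a linear isomorphism $\iota : \Lambda_S \rightarrow \BF$ with $\iota(1) = \vac$, by:
\begin{gather}
G_\pm = \exp \left[ \sum_{k=1}^\infty \frac 1k a_{\pm k} \left( \frac {\ep}{\vs(k\ep)} \right) \right] \label{eqn:g} \\
\iota \circ p_k(\gamma) = (-1)^k a_{-k} \left( \frac {\ep \, \vs(rk\ep)}{\vs(r\ep)^2} \ch(\psi^r \gamma) \right) \circ \iota \label{eqn:iota}
\end{gather}
For the Ext operator, let $\CM'$ be the moduli space attached to a second pair $(r,c_1')$ satisfying \eqref{eqn:coprime}. Given $l \in H^2(S)$, put $\chi(l) = 2 + \frac 12 \int_S l^2$ and:
$$
\CE = \chi(rl) - \pi_*(\CU^\vee \otimes \CU' \otimes e^l) \in K(\CM_d \times \CM'_{d'})
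$$
Given a mass parameter $\nu$, consider the symmetrized exterior algebra:
$$
\hw_\nu(\CE) = e^{\nu \cdot \mathrm{rank}(\CE)/2} \cdot \det(\CE)^{1/2} \cdot \sum_{i=0}^\infty (-e^{-\nu})^i \wedge^i (\CE^\vee)
$$
The \underline{Ext operator} $\bA_{\nu,l}$ is the correspondence from $\CM$ to $\CM'$ with kernel $\hw_\nu(\CE)$. \\

\begin{theorem}
\label{thm:formulas}
For every $r$, we have:
\begin{equation}
\label{eqn:gamma}
\Theta \, \Gamma_S = \pr_\CM \nabla^{1/2} G_- G_+ \nabla \iota
\end{equation}
and, with $f_k = \ep \, \vs(k(\nu + rl))/\vs(k\ep)$:
\begin{equation}
\label{eqn:ext}
\Theta \bA_{\nu,l} \Theta^{-1} = \pr_{\CM'} \exp \left[ -\sum_{k=1}^\infty \frac {(-1)^{k}}k a_{-k}(f_k) \right] \exp \left[ \sum_{k=1}^\infty \frac {(-1)^k}k a_{k}(f_k) \right]
\end{equation}
\end{theorem}

\noindent Formula \eqref{eqn:gamma} yields all relations between universal classes (Corollary \ref{cor:relations}). Formula \eqref{eqn:ext} computes the partition functions of the cyclic quiver gauge theories on $S \times S^1$ whose nodes have rank $r$ and satisfy \eqref{eqn:coprime} (Corollary \ref{cor:quiver}). \\

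\noindent The map $\Theta$ is built from an operator of Markman (\cite{M}), in the form for non-integral isometries given by Oberdieck (\cite{O}). The rescaling of $H^*(S)$ that we use also underlies Oberdieck's proof of a conjecture of \cite{GK} on Segre numbers. Those results concern one moduli space at a time. Our main observation is that they can be made to intertwine the correspondences between different moduli spaces: the push-forward formula for a rank $r$ Hecke correspondence turns into Frobenius' formula for the character of an $r$--cycle. The idea that rank $r$ amounts to rank $1$ on an $r$--fold cover of a torus appears in physics in \cite{MNVW}, and restrictions of Fock modules to sublattices were studied algebraically in \cite{BG}. \\

\noindent We make no claim about homologically trivial classes in algebraic $K$--theory, nor about the surfaces other than K3 which are allowed in \cite{Univ}. \\

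\section{The case of rank one}
\label{sec:one}

\subsection{}

We need four identities in $\BF$. We will state them for an arbitrary Frobenius algebra, as this allows us to reduce them to facts about Schur functions. \\

\noindent Let $A$ be a finite-dimensional commutative algebra over a field of characteristic $0$, with a linear form $\int$ whose associated pairing is non-degenerate. For dual bases $\gamma_i, \gamma^i$, put $\Delta = \sum \gamma_i \otimes \gamma^i$ and $\be = \sum \gamma_i \gamma^i$. Even power series in $\ep$ are interpreted by setting $\ep^2 = -\be$. The \underline{Fock space} $\BF_A = \bigoplus_N \BF_A^N$ is generated from $\vac$ by operators satisfying:
$$
[a_k(\gamma), a_{k'}(\gamma')] = -k \, \delta_{k+k'}^0 \int \gamma \gamma'
$$
where $a_k(\gamma)$ lowers $N$ by $k$, and $a_0 = 0$. It has a non-degenerate pairing $\langle \cdot, \cdot \rangle$ for which $\vac$ has square $1$ and the adjoint of $a_k(\gamma)$ is $(-1)^k a_{-k}(\gamma)$. Set:
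$$
a_k = \sum_i a_k(\gamma_i) \otimes \gamma^i, \qquad \one = \exp(a_{-1}(1))\vac
$$
and define $W_n(s)$ and $G_\pm$ by \eqref{eqn:w} and \eqref{eqn:g}. In a commutator of two $A$--valued operators, the two operators will always use different factors of $A \otimes A$. \\

\subsection{}
\label{sub:taut}

Define operators $\ch_k(\CI)$ by:
\begin{equation}
\label{eqn:chi}
\sum_{k=0}^\infty s^k \ch_k(\CI) = \frac {\vs(s\ep)}{\ep} W_0(s)
\end{equation}
They commute, by \eqref{eqn:id 1} below, so we may treat them as the Chern character of a formal class $\CI$ and build other characteristic classes from them. Let $\CI'$ be the same class acting on a second copy of $\BF_A$. For $l \in A$, put:
$$
\ch(\CE_l) = \int \Big(1 - \ch(\CI^\vee) \ch(\CI') \Big) \frac {e^l \ep^2}{\vs(\ep)^2}
$$
The same expression with $\CI' = \CI$ and $l = 0$ defines $\ch(\CT)$. We will write:
$$
O = \sqrt{\td(\CT)} \cdot \one, \qquad \nabla = \exp\left[ - \int \ch_3(\CI) \right], \qquad T = \nabla^{1/2} G_- G_+ \nabla
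$$
and define an operator $\bA$ by $\langle \bA x, x' \rangle = \langle x \otimes x', \hw_\nu(\CE_l) \cdot O \otimes O \rangle$. Finally, let:
\begin{equation}
\label{eqn:y}
\sum_{k=0}^\infty s^k u_k = \frac {\vs(rs\ep)}{\ep} W_0(s), \qquad Y(z) = z^r \exp \left[ - \sum_{k=1}^\infty \frac {(k-1)! \, u_k}{z^k} \right]
\end{equation}
Thus $Y(z)$ is the Chern polynomial $\sum (-1)^k c_k z^{r-k}$ of a rank $r$ class with Chern character $\sum u_k$. The symbol $\Res$ denotes the coefficient of $z^{-1}$. \\

\noindent Give $a_k, \be, l, \int$ the degrees $1-k, 2, 1, -2$. Fix summands $\BF_A^N$ as source and target, and fix the powers of $s$, $t$ and $e^{\nu/2}$. Each side of the identities below then has finitely many terms of any given degree, and the identities are meant degree by degree. \\

\begin{proposition}
\label{prop:identities}
For any $A$ and any $r,k>0$, we have:
\begin{gather}
[W_n(s), W_{n'}(t)] = - \Delta \cdot \frac {\vs((nt-n's)\ep)}{\ep} W_{n+n'}(s+t) \label{eqn:id 1} \\
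W_{\pm r}(s) \one = \pm \frac {(-1)^r}r \Res \Big( e^{sz} Y(z)^{\mp 1} \Big) \one \label{eqn:id 2} \\
T \vac = O, \qquad W_0(k) T = (-1)^k T a_{-k} \label{eqn:id 3} \\
\bA = \exp \left[ -\sum_{j=1}^\infty \frac {(-1)^{j}}j a_{-j}(f_j) \right] \exp \left[ \sum_{j=1}^\infty \frac {(-1)^j}j a_{j}(f_j) \right] \label{eqn:id 4}
\end{gather}
where $f_j = \ep \, \vs(j(\nu + l))/\vs(j\ep)$. \\
\end{proposition}

\subsection{}
\label{sub:plane}

We begin the proof with the one-dimensional algebra $A$ for which $\int 1 = -\ep^{-2}$, with $\ep$ and $l$ indeterminates. This is the equivariant affine plane with opposite weights. Working degree by degree now means expanding in $\ep$ and $l$. \\

\noindent Identify $\BF_A$ with the ring of symmetric functions by $a_k = \ep \alpha_k$. Here $\alpha_{-k}$ is multiplication by the $k$--th power sum, and $\alpha_k = \alpha_{-k}^\dagger$ is its adjoint for the pairing $(\cdot,\cdot)$ that makes the Schur functions $s_\lambda$ orthonormal. Then:
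$$
a_k(\gamma) = - \frac {\gamma \alpha_k}{\ep}, \qquad \langle s_\lambda, s_\mu \rangle = (-1)^{|\lambda|} \delta_\lambda^\mu, \qquad \one = \sum_\lambda \frac {s_\lambda}{\prod_h (-h\ep)}
$$
where $h$ runs over the hook lengths of $\lambda$. Let $q = e^\ep$. For a sequence of half-integers with $x_i = \frac 12 - i$ for large $i$, let $|x_1,x_2,\dots\rangle$ be the antisymmetric symbol which equals $s_\lambda$ when $x_i = \lambda_i - i + \frac 12$. The boson-fermion correspondence gives:
\begin{equation}
\label{eqn:fermion}
W_n(s) |x_1,x_2,\dots\rangle = \ep \sum_i q^{s(x_i - n/2)} |\dots,x_i - n,\dots\rangle
\end{equation}
where for $n=0$ the tail is summed as a geometric series. In other words, $W_n(s)/\ep$ is the operator $\CE_n(s\ep)$ of \cite[Section 2.2]{OP}. Formula \eqref{eqn:id 1} is the relation $[\CE_a(z), \CE_b(w)] = \vs(aw-bz)\CE_{a+b}(z+w)$ of \emph{loc. cit.} \\

\noindent Let $c(\square)$ be the content of a box and $c(\lambda) = \sum_{\square \in \lambda} c(\square)$. By \eqref{eqn:fermion}, the eigenvalue of \eqref{eqn:chi} on $s_\lambda$ is $I_\lambda(q^s)$, where:
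$$
I_\lambda(q) = 1 + (q - 2 + q^{-1}) \sum_{\square \in \lambda} q^{c(\square)}
$$
Hence $\nabla s_\lambda = q^{c(\lambda)} s_\lambda$. The eigenvalue of $\ch(\CT)$ is the familiar character $\sum_h (q^h + q^{-h})$ of the tangent space to the Hilbert scheme of the plane. Therefore:
$$
O = \sum_\lambda O_\lambda s_\lambda, \qquad O_\lambda = \frac {(-1)^{|\lambda|}}{\prod_h \vs(h\ep)}
$$

\subsection{}

For this $A$, identity \eqref{eqn:id 2} is Frobenius' computation (cf. \cite[I.7, Example 7]{Mac}), which we include in order to fix the constants. Take $\lambda$ and $n \geq \text{length}(\lambda) + r$, and put $b_i = \lambda_i + n - i$ for $i \leq n$. The hook length formula reads:
$$
(s_\lambda, \one) = (-\ep)^{-|\lambda|} \frac {\prod_{i<j} (b_i - b_j)}{\prod_i b_i!}
$$
By antisymmetry, it remains valid when one $b_i$ is changed by $\pm r$, with the convention $1/b! = 0$ for $b<0$. Since $W_{\pm r}(s)^\dagger = W_{\mp r}(s)$, formula \eqref{eqn:fermion} gives:
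\begin{equation}
\label{eqn:frobenius}
\frac {(s_\lambda, W_{\pm r}(s)\one)}{(s_\lambda, \one)} = (-1)^r \ep^{1 \mp r} \sum_{i=1}^n q^{s(x_i \pm r/2)} R_i^\pm
\end{equation}
where:
$$
R_i^\pm = \frac {b_i!}{(b_i \pm r)!} \prod_{j \neq i} \frac {b_i \pm r - b_j}{b_i - b_j}
$$
On the other hand, $\sum s^k u_k$ acts on $s_\lambda$ by:
$$
\sum_{i=1}^n \left( q^{s(x_i + r/2)} - q^{s(x_i - r/2)} \right) + \sum_{j=1}^r q^{s(\frac {r+1}2 - n - j)}
$$
Thus, in the variable $w$ given by $z = \ep(w - n + \frac 12)$, the eigenvalue of $Y(z)$ is:
$$
\ep^r \prod_{j=1}^r \left(w - \tfrac r2 + j \right) \prod_{i=1}^n \frac {w - b_i - \frac r2}{w - b_i + \frac r2}
$$
The first product cancels the denominators with $b_i \in \{0,\dots,r-1\}$. So the poles of $Y(z)^{\mp 1}$ are simple and lie among the points $w = b_i \pm \frac r2$, that is, $z = \ep(x_i \pm \frac r2)$. The residue in $z$ at such a point is $\pm r \ep^{1 \mp r} R_i^\pm$. Summing these residues against $e^{sz}$ and comparing with \eqref{eqn:frobenius}, we obtain \eqref{eqn:id 2}. \\

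\subsection{}

For the same $A$, identities \eqref{eqn:id 3} and \eqref{eqn:id 4} are forms of the results of \cite{GHT} and \cite{CNO}. We prove the first by the shift symmetry of \cite{NT}. \\

\noindent The coefficient of $s_\lambda$ in $G_- \vac$ is $s_\lambda(q^{1/2}, q^{3/2}, \dots) = q^{-c(\lambda)/2} O_\lambda$, so $T\vac = O$. Next, let $W(z)$ be the series \eqref{eqn:w} at $s = k$, and let $Q(z) = \prod_{i=1}^k (1 - q^{i - (k+1)/2}z)$. The Heisenberg relations give:
$$
W(z) G_- = Q(z^{-1}) G_- W(z), \qquad G_+ W(z) = Q(z) W(z) G_+
$$
As $Q(z^{-1}) = (-z)^{-k} Q(z)$, we find $W_0(k) G_- G_+ = (-1)^k G_- G_+ W_{-k}(k)$. Replacing $x_i$ by $x_i + k$ increases $c(\lambda)$ by $k(x_i + \frac k2)$, so $W_{-k}(k) = \nabla a_{-k} \nabla^{-1}$ by \eqref{eqn:fermion}. This proves \eqref{eqn:id 3}. \\

\noindent Following \cite{CNO}, we deduce \eqref{eqn:id 4} by composing two copies of $T$. Abbreviate $\vs_k = \vs(k\ep)$. Formula \eqref{eqn:id 3} says that:
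$$
T^\dagger s_\lambda = O_\lambda \exp \left[ \sum_{k=1}^\infty \frac {(-1)^k I_\lambda(q^k)}{k \vs_k} \alpha_{-k} \right] \vac
$$
Changing $\ep$ to $-\ep$, while keeping the $\alpha_k$ fixed, takes $T$ to $\overline{T} = \nabla^{-1/2} G_-^{-1} G_+^{-1} \nabla^{-1}$ and $O_\mu$ to $(-1)^{|\mu|} O_\mu$. Put $y = e^{-\nu - l}$ and $C = \exp [ - \sum_k y^k/(k\vs_k^2) ]$, and let $N$ denote the grading operator. Pairing two exponentials, we get:
\begin{align*}
(s_\mu, \overline{T} y^N T^\dagger s_\lambda) &= (-1)^{|\mu|} O_\lambda O_\mu \exp \left[ - \sum_{k=1}^\infty \frac {y^k I_\lambda(q^k) I_\mu(q^{-k})}{k \vs_k^2} \right] \\
&= (-1)^{|\mu|} O_\lambda O_\mu \cdot C \, y^{\frac {|\lambda|+|\mu|}2} q^{\frac {c(\lambda) - c(\mu)}2} \, \hw_{\lambda\mu}
\end{align*}
where $\hw_{\lambda\mu}$ is the eigenvalue of $\hw_\nu(\CE_l)$ on $s_\lambda \otimes s_\mu$. The second line holds because on this vector $\ch(\CE_l) = e^l (I_\lambda(q^{-1})I_\mu(q) - 1)/\vs_1^2$, a character of rank $|\lambda|+|\mu|$ and determinant $e^{l(|\lambda|+|\mu|)} q^{c(\mu) - c(\lambda)}$. Meanwhile, normal ordering gives:
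$$
\overline{T} y^N T^\dagger = \nabla^{-1/2} G_-^{-1} G_+^{-1} y^N G_- G_+ \nabla^{1/2} = C \, \nabla^{-1/2} y^{N/2} B \, y^{N/2} \nabla^{1/2}
$$
where:
$$
B = \exp \left[ \sum_{k=1}^\infty \frac {\vs(k(\nu+l))}{k\vs_k} \alpha_{-k} \right] \exp \left[ - \sum_{k=1}^\infty \frac {\vs(k(\nu+l))}{k\vs_k} \alpha_{k} \right]
$$
Hence $(s_\mu, B s_\lambda) = (-1)^{|\mu|} O_\lambda O_\mu \hw_{\lambda\mu}$. By definition, $(s_\mu, \bA s_\lambda) = (-1)^{|\lambda|} O_\lambda O_\mu \hw_{\lambda\mu}$. So $\bA = (-1)^N B (-1)^N$, which is \eqref{eqn:id 4}. \\

\begin{proof}[Proof of Proposition \ref{prop:identities}]
In each degree, the identities just proved are Laurent polynomial in $\be$ and polynomial in $l$. They therefore hold for all one-dimensional algebras. If $A = A_1 \times A_2$, then $\BF_A = \BF_{A_1} \otimes \BF_{A_2}$. Each of $\one, O, T, \bA$ is then a tensor product, while $\Delta$, $W_n(s)$ and $Y(z)$ split into one component for each factor. So the identities hold for $A = \BC^n$ with $\int (x_1,\dots,x_n) = \sum x_p/\be_p$, for all $n$ and all $\be_p \neq 0$. \\

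\noindent For general $A$, take the difference of the two sides of an identity, in one degree. Take its matrix coefficient between monomials $a_{-k_1}(\gamma_1)a_{-k_2}(\gamma_2)\cdots\vac$, and integrate any free factors of $A$ against further elements $\gamma_i$. Moving annihilation operators to the right expresses the result as a finite sum over graphs, with a copy of $\Delta$ on each edge. We have $\Delta(\gamma \otimes 1) = \Delta(1 \otimes \gamma)$ and $(\int \otimes \,\mathrm{Id})\Delta = 1$, and multiplication sends $\Delta$ to $\be$. So each connected graph evaluates to a quantity:
\begin{equation}
\label{eqn:traces}
\int \be^j \, l^{j_0} \gamma_1^{j_1} \gamma_2^{j_2} \cdots
\end{equation}
Our matrix coefficient is thus a polynomial $\Pi$ in finitely many of the quantities \eqref{eqn:traces}, and $\Pi$ does not depend on $A$. \\

\noindent For $A = \BC^n$, the quantity \eqref{eqn:traces} equals $\sum_{p=1}^n \be_p^{j-1} l_p^{j_0} \gamma_{1,p}^{j_1} \cdots$. One of these sums is $\int \be = n$. The others are power sums of distinct non-constant Laurent monomials. Such monomials are linearly independent modulo constants, so for large $n$ their power sums have independent differentials at a general point. Hence $\Pi$ vanishes identically when $\int \be$ is set equal to any large integer. It follows that $\Pi = 0$.
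\end{proof}

\subsection{}
\label{sub:hilb}

Now let $A = H^*(S)$, so that $\be = c_2(S)$ and $\be^2 = 0$. By \cite{Nak, G}, with the signs of \cite{LQW 2}, we have $\BF_A = \BF$. The form $\langle \cdot, \cdot \rangle$ is the Poincar\'e pairing, and $\one$ is the sum of the units. Our degree is half the cohomological one, so all sums over degrees are finite. \\

\noindent Let $\mathcal{Z} \subset S^{[N]} \times S$ be the universal subscheme. Theorem 4.6 of \cite{LQW 2} states that multiplication by the part of $\ch(\CO_{\mathcal{Z}}) \td_S$ of degree $k+2$ is the operator:
$$
- \sum_{\text{length}(\lambda) = k+2} \frac {a_\lambda}{\lambda^!} + \be \sum_{\text{length}(\lambda) = k} \frac {\sum_i \lambda_i^2 - 2}{24} \cdot \frac {a_\lambda}{\lambda^!}
$$
Here $\lambda$ runs over non-empty multisets of non-zero integers with sum $0$, $a_\lambda$ is the normally ordered product, and $\lambda^!$ is the product of the factorials of the multiplicities. Since $\td_S = 1 + \frac {\be}{12}$ and $\frac {\vs(ks\ep)}{k\ep} = s(1 - \frac {k^2s^2\be}{24})$, this says exactly that \eqref{eqn:chi} is multiplication by the Chern character of the universal ideal sheaf $\CI$. \\

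\noindent By Riemann--Roch, the objects of Subsection \ref{sub:taut} now have their geometric meaning: $\CT$ is the tangent bundle, $\CE_l = \chi(l) - \pi_*(\CI^\vee \otimes \CI' \otimes e^l)$, and $\nabla$ is as in the Introduction. We will also use the fact that the K\"unneth components of the classes $\ch_k(\CI)$ generate the ring $H^*(S^{[N]})$ (\cite{LQW 1}). \\

\section{The case of arbitrary rank}
\label{sec:any}

\subsection{}
\label{sub:markman}

Let $v$ be the Mukai vector of $\CM_d$ and write $N = N_d$, so that $v^2 = 2N-2$ for the Mukai pairing. By \eqref{eqn:coprime}, every slope semistable sheaf with this Mukai vector is slope stable. We may therefore replace $H$ by a nearby generic polarization without changing $\CM_d$. \\

\noindent We use the following theorem of Markman (\cite{M}, as formulated in \cite[Theorem 2.4]{O}). Suppose $N \geq 2$, let $\CF$ be a universal sheaf, and let $\phi$ be a complex isometry of the Mukai pairing with $\phi(v) = (1,0,1-N)$. Then there is a graded ring isomorphism $\theta : H^*(\CM_d) \rightarrow H^*(S^{[N]})$, preserving integrals and Chern classes of tangent bundles, such that:
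\begin{equation}
\label{eqn:markman}
(\theta \otimes \phi) \left( \ch(\CF) \sqrt{\td_S} \right) = e^\beta \ch(\CI) \sqrt{\td_S} \qquad \text{for some } \beta \in H^2(S^{[N]})
\end{equation}
Let $\psi$ be the ring automorphism of $H^*(S)$ which multiplies $H^{2j}$ by $r^j$. We have:
\begin{equation}
\label{eqn:psi}
\psi \circ \ch = \ch \circ \,\psi^r, \quad \psi(\ep^2) = (r\ep)^2, \quad (\psi \otimes \psi) \Delta = r^2 \Delta, \quad \int_S \psi(\gamma) = r^2 \int_S \gamma
\end{equation}
In particular, $\psi/r$ is an isometry of the Mukai pairing. \\

\begin{proposition}
\label{prop:adams}
Whenever $N = N_d \geq 0$, there is a unique graded ring isomorphism $\theta : H^*(\CM_d) \rightarrow H^*(S^{[N]})$ such that:
\begin{equation}
\label{eqn:adams}
(\theta \otimes \psi) \ch(\CU) = \frac {\vs(r\ep)}{\vs(\ep)} \ch(\CI)
\end{equation}
It preserves integrals and Todd classes. \\
\end{proposition}

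\begin{proof}
Uniqueness holds because \eqref{eqn:adams} prescribes $\theta^{-1}$ on ring generators. As $\sqrt{\td_S} = \ep/\vs(\ep)$, formula \eqref{eqn:adams} is equivalent to:
\begin{equation}
\label{eqn:adams 2}
\left(\theta \otimes \tfrac {\psi}r \right) \left( \ch(\CU) \sqrt{\td_S} \right) = \ch(\CI) \sqrt{\td_S}
\end{equation}
The isometry $\phi = \frac {\psi}r \circ e^{-c_1/r}$ does not depend on $d$, and it sends $v$ to $(1,0,1-N)$. If $N = 0$, then $\CM_d$ is a point and this is all that \eqref{eqn:adams 2} asserts. \\

\noindent If $N \geq 2$, then \eqref{eqn:markman} gives \eqref{eqn:adams 2} up to a factor $e^{\beta'}$ with $\beta' \in H^2(S^{[N]})$. Both $\CU$ and $\CI$ have zero first Chern class, so $\beta' = 0$. \\

\noindent If $N = 1$, then $\CM_d$ is a K3 surface, and $\kappa = \ch(\CU)\sqrt{\td_{\CM_d \times S}}$ induces an isometry $H^*(S) \rightarrow H^*(\CM_d)$ (\cite{Mu}). The class $\kappa$ has rank $r$ and no component in $H^2(\CM_d \times S)$. The image of the point class is isotropic, so it equals $r \in H^0$. Orthogonality then forces:
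$$
\kappa = r (1 \otimes 1) + \kappa_2 + \tfrac 1r (\mathrm{pt} \otimes \mathrm{pt})
$$
where $\kappa_2$ induces an isometry $H^2(S) \rightarrow H^2(\CM_d)$. The same holds for $\CI$ on $S^{[1]} \times S$, with $r=1$. The isometry $H^2(\CM_d) \rightarrow H^2(S^{[1]})$ that matches the two classes $\kappa_2$ extends to the required ring isomorphism.
\end{proof}

\noindent We can now define the isomorphism of Theorem \ref{thm:hecke}. For $x \in K(\CM_d \times S^j)$, put:
$$
\Theta(x) = (\theta \otimes \psi^{\otimes j}) \left( \ch(x) \sqrt{\td_{\CM_d}} \right)
$$
Let $u(t) = \sum t^k \ch_k(\CU)$ and $Y_\CU(z) = \sum (-1)^k c_k(\CU) z^{r-k}$. By \eqref{eqn:chi} and \eqref{eqn:adams}:
\begin{equation}
\label{eqn:transport}
(\theta \otimes \psi) u(t) = \frac {\vs(rt\ep)}{\ep} W_0(t), \qquad (\theta \otimes \psi) Y_\CU(z) = Y(z)
\end{equation}
where we identify a class with the operator of multiplication by it. \\

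\subsection{}
\label{sub:hecke}

Let $\fZ$ be the space of pairs $\CF \supset \CF'$ of stable sheaves, with quotient of length one supported at a point $x$. It has maps $p_-$, $p_+$, $p_S$ to $\CM_d$, $\CM_{d+1}$, $S$ which record $\CF$, $\CF'$, $x$. Let $\CL$ be the line bundle with fibers $\CF_x/\CF'_x$, twisted by the same root of the determinant as $\CU$, and let $\ell = c_1(\CL)$. We recall three facts from \cite[Section 2]{Shuf}:

\begin{itemize}
\item The universal sheaf is the cokernel of an injection $E_1 \rightarrow E_0$ of vector bundles.

\item The variety $\fZ$ is smooth and projective. Over $\CM_d \times S$, it is the regular zero locus of $E_1 \rightarrow \CL$ in the bundle of quotient lines $E_0 \twoheadrightarrow \CL$. Over $\CM_{d+1} \times S$, it is the regular zero locus of $\CL \rightarrow E_0$ in the bundle of lines $\CL \subset E_1$.

\item On $\fZ \times S$ we have $p_-^*\CU - p_+^*\CU = \CL \otimes \CO_\Delta$, with $\CO_\Delta$ pulled back from $S \times S$.
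\end{itemize}

\noindent The projective bundle formula therefore gives:
\begin{equation}
\label{eqn:push}
(p_- \times p_S)_* e^{s\ell} = \Res \frac {e^{sz}}{Y_\CU(z)}, \quad (p_+ \times p_S)_* e^{s\ell} = (-1)^{r-1} \Res \Big( e^{sz} Y_\CU(z) \Big)
\end{equation}
Consider the following operators $H^*(\CM) \rightarrow H^*(\CM \times S)[s]$:
$$
X_+(s) = (p_- \times p_S)_* (e^{s\ell} p_+^*), \qquad X_-(s) = (-1)^r (p_+ \times p_S)_* (e^{s\ell} p_-^*)
$$

\begin{proposition}
\label{prop:cohomology}
We have $(\theta \otimes \psi) X_\pm(s) \theta^{-1} = (-1)^r r \, W_{\pm r}(s)$. \\
\end{proposition}

\begin{proof}
Denote the left-hand side by $\widehat{X}(s)$, and the difference of the two sides by $D(s)$. By \eqref{eqn:transport} and \eqref{eqn:push}, we have $\widehat{X}(s) \one = \pm \Res (e^{sz} Y(z)^{\mp 1}) \one$ in the degrees $N_d$. So \eqref{eqn:id 2} shows that $D(s)$ annihilates the unit of every $\BF^{N_d}$. \\

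\noindent Since $\ch(\CO_\Delta) = \Delta \cdot \vs(\ep)^2/\ep^2$, the third fact above implies:
$$
[u(t), X_\pm(s)] = \pm \Delta \cdot \frac {\vs(t\ep)^2}{\ep^2} X_\pm(s+t)
$$
Apply $\theta \otimes \psi \otimes \psi$, use \eqref{eqn:psi} and \eqref{eqn:transport}, and divide by $\vs(rt\ep)/\ep$. We obtain:
$$
[W_0(t), \widehat{X}(s)] = \pm \Delta \cdot \frac {\vs(rt\ep)}{\ep} \widehat{X}(s+t)
$$
By \eqref{eqn:id 1}, the operator $W_{\pm r}(s)$ satisfies the same relation, and hence so does $D(s)$. The space of vectors annihilated by $D(s)$ for all $s$ is thus preserved by the K\"unneth components of the $\ch_k(\CI)$. It contains the units, so it is all of $\BF_\CM$.
\end{proof}

\subsection{}

In our normalization, the operators of \cite{Hecke, Univ} with $|n| \leq 1$ are:
\begin{gather*}
P_{0,m} = \text{multiplication by } \mathrm{sign}(m) \, \psi^m(\CU) \\
P_{1,m} = (p_- \times p_S)_* (\CL^m \otimes p_+^*), \qquad P_{-1,m} = (-1)^r (p_+ \times p_S)_* (\CL^{m-r} \otimes p_-^*)
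\end{gather*}
where $\psi^{-m}(\CU) = \psi^m(\CU^\vee)$.\footnote{Using a universal sheaf $\CF$ instead of $\CU$ multiplies $P_{n,m}$ by $(\det \CF)^{m/r}$, which commutes with the Hecke operators. Our sign in $P_{-1,m}$ is the one in the contour integral formula of \cite{Univ}. The opposite sign would multiply $P_{-n,m}$ by $(-1)^n$ for $n>0$.} The remaining operators are determined by the following case of the elliptic Hall relations, specialized to a surface with trivial canonical bundle. If $w,w' \in \BZ^2$ are primitive, their first coordinates have the same sign, and $\det(w,w') = \gcd(w+w')$, then:
\begin{equation}
\label{eqn:eha}
[P_w, P_{w'}] = - \Delta_* P_{w+w'}
\end{equation}
Here $\Delta_*$ is the push-forward along the diagonal of $S$, which is injective. \\

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
The case $n=0$ is \eqref{eqn:transport} at $t=m$. For $n = \pm 1$, we need the Todd class of $\fZ$. Write $\CU_x = (p_- \times p_S)^*\CU$ and omit pull-backs. The first description of $\fZ$ gives:
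$$
\CT_\fZ = \CT_{\CM_d} + \CT_S + \CU_x^\vee \CL - 1
$$
so $c_1(\CT_\fZ) = r\ell$. The formula $\CT_\CM = 2 - \pi_*(\CU^\vee \otimes \CU)$ and the third fact in Subsection \ref{sub:hecke} give:
$$
\CT_{\CM_{d+1}} = \CT_{\CM_d} + \CT_S + \CU_x^\vee \CL + \CU_x \CL^{-1} - 2
$$
The tangent bundles of $\CM_d$ and $S$ are self-dual, so $\CT_\fZ + \CT_\fZ^\vee = \CT_{\CM_d} + \CT_{\CM_{d+1}} + \CT_S$. Therefore:
$$
\td_\fZ = e^{r\ell/2} \sqrt{\td_{\CM_d} \td_{\CM_{d+1}} \td_S}
$$
By Riemann--Roch, the map $\ch(\cdot) \sqrt{\td_\CM}$ takes $P_{\pm 1,m}$ to $\frac {\vs(\ep)}{\ep} X_\pm(m \pm \frac r2)$. Since $\psi$ sends $\vs(\ep)/\ep$ to $\vs(r\ep)/(r\ep)$, Proposition \ref{prop:cohomology} proves \eqref{eqn:hecke} for $n = \pm 1$. \\

\noindent We continue by induction on $|n|$. For $n \geq 2$, write $(n,m) = g(a,b)$. Choose $w$ with $\det(w,(a,b)) = 1$ and with first coordinate in $\{1,\dots,a\}$, and put $w' = (n,m) - w$. Both vectors are primitive, their first coordinates lie strictly between $0$ and $n$, and $\det(w,w') = g$. For $n \leq -2$, use the negatives of the vectors chosen for $(-n,-m)$. The induction hypothesis and \eqref{eqn:id 1} give:
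$$
\Theta [P_w, P_{w'}] \Theta^{-1} = - \Delta \cdot \frac {\vs(r\ep)^2}{\ep^2} \cdot (-1)^{rn} \frac {\vs(rg\ep)}{\ep} W_{rn} \left(m + \frac {rn}2 \right)
$$
By \eqref{eqn:psi}, the map $\Theta$ turns $\Delta_*$ into multiplication by $\Delta \cdot \vs(r\ep)^2/\ep^2$. So \eqref{eqn:eha} yields \eqref{eqn:hecke}.
\end{proof}

\subsection{}

To prove Theorem \ref{thm:voa}, we give the oscillator $a_k$ the mode number $\frac kr$. Let $\zeta = e^{2\pi i/r}$. For $j \in \BZ/r\BZ$, let $\gamma^{(j)}$ be the current of $\gamma \in H^*(S)$ in the $j$--th factor of $\CH^{\otimes r}$. The fields:
\begin{equation}
\label{eqn:twisted}
\gamma^{(j)}(z) = \frac 1r \sum_{k \in \BZ} \zeta^{-jk} a_k(\gamma) z^{-\frac kr - 1}
\end{equation}
satisfy the Heisenberg relations twisted by the cyclic permutation of the factors. By the standard construction (\cite{DL}), they make $\BF$ a twisted $\CH^{\otimes r}$--module. The field of a monomial in the currents is the normally ordered product of derivatives of \eqref{eqn:twisted}, plus terms in which some pairs of factors are replaced by scalar multiples of powers of $z$. The vector $\vac$ has conformal weight:
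$$
24 \cdot \frac 14 \sum_{j=1}^{r-1} \frac jr \left(1 - \frac jr \right) = \frac {r^2-1}r
$$

\begin{proof}[Proof of Theorem \ref{thm:voa}]
The fields of $\CV_r$ have integer modes, so they preserve $\BF_\CM \cong K(\CM)$. The operator $L_0$ acts on $\BF^{N_d}$ by $(N_d + r^2 - 1)/r = d - \frac {r-1}{2r}c_1^2$. \\

\noindent We claim that the span of the modes of $\CV_r$ contains all the operators:
\begin{equation}
\label{eqn:modes}
\sum_{k_1 + \dots + k_p = rn} F(k_1,\dots,k_p) :\! a_{k_1}(\gamma_1) \cdots a_{k_p}(\gamma_p) \!:
\end{equation}
where $F$ is a polynomial. Indeed, consider the modes of the invariant vector $\sum_j \gamma^{(j)}_{1,-m_1} \cdots \gamma^{(j)}_{p,-m_p} \vac$. They have the form \eqref{eqn:modes} with:
$$
F = r^{1-p} \prod_{i=1}^p \binom {-k_i/r - 1}{m_i - 1}
$$
up to operators \eqref{eqn:modes} with fewer factors. These functions span all polynomials, so the claim follows by induction on $p$. Since $\vs(ks\ep)/(k\ep)$ is polynomial in $k$, formula \eqref{eqn:hecke} writes the K\"unneth components of $P_{n,m}$ as locally finite sums of operators \eqref{eqn:modes}. \\

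\noindent On a given $\BF^N$, only finitely many summands of \eqref{eqn:modes} act non-trivially, and we may choose $F$ to isolate any one of them. Normally ordered monomials span $\mathrm{Hom}(\BF^N, \BF^{N'})$. So the modes realize every linear map $\BF^{N_d} \rightarrow \BF^{N_{d'}}$. Any submodule is graded by $L_0$, and irreducibility follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formulas}]
The Chern character of $\Gamma_S(p_k(\gamma))$ is $\int_S u(k) \ch(\gamma) \td_S$. By \eqref{eqn:psi} and \eqref{eqn:transport}, $\Theta$ takes multiplication by $\Gamma_S(p_k(\gamma))$ to:
$$
\int_S W_0(k) \cdot \frac {\ep \, \vs(rk\ep)}{\vs(r\ep)^2} \ch(\psi^r \gamma)
$$
Moreover, $\Theta \, \Gamma_S(1) = \pr_\CM O$. By \eqref{eqn:id 3} and \eqref{eqn:iota}, the two sides of \eqref{eqn:gamma} agree on $1$, and they intertwine $p_k(\gamma)$ with the same operator. So they are equal. \\

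\noindent For the Ext operator, \eqref{eqn:psi} and \eqref{eqn:adams} give:
$$
(\theta \otimes \theta) \int_S \ch(\CU^\vee) \ch(\CU') \frac {e^l \ep^2}{\vs(\ep)^2} = \int_S \ch(\CI^\vee) \ch(\CI') \frac {e^{rl} \ep^2}{\vs(\ep)^2}
$$
Thus $\theta \otimes \theta$ sends $\ch(\CE)$ to the class $\ch(\CE_{rl})$ of Subsection \ref{sub:taut}. By Riemann--Roch, the map $\ch(\cdot)\sqrt{\td}$ takes $\bA_{\nu,l}$ to the correspondence with kernel $\ch(\hw_\nu(\CE)) \sqrt{\td_{\CM \times \CM'}}$. As $\theta$ preserves integrals and Todd classes, $\Theta \bA_{\nu,l} \Theta^{-1}$ is the block $\BF_\CM \rightarrow \BF_{\CM'}$ of the operator $\bA$, with $l$ replaced by $rl$. Now apply \eqref{eqn:id 4}.
\end{proof}

\subsection{}

We end with two consequences of Theorem \ref{thm:formulas}. Write $G_- = \sum_{j \geq 0} h_j$, where $h_j$ raises $N$ by $j$. The map $G_+ \nabla \iota : \Lambda_S \rightarrow \BF$ is a bijection and $h_0 = 1$, so the kernel of \eqref{eqn:gamma} in degree $N$ can be read off directly. \\

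\begin{corollary}
\label{cor:relations}
Let $N = N_d$. The ring $K(\CM_d)$ is the quotient of $\Lambda_S$ by the image under $\iota^{-1} \nabla^{-1} G_+^{-1}$ of the subspace:
$$
\bigoplus_{j > N} \BF^j \ \oplus \ \bigoplus_{j < N} (1 - h_{N-j}) \BF^j
$$
\end{corollary}

\noindent Now take moduli spaces $\CM^{(1)},\dots,\CM^{(p)}$ of rank $r$ satisfying \eqref{eqn:coprime}, and extend all indices periodically modulo $p$. Let $\bA_i = \bA_{\nu_i,l_i}$ be Ext operators from $\CM^{(i+1)}$ to $\CM^{(i)}$. The partition function of the corresponding cyclic quiver is:
$$
Z = \Tr \left( x_1^N \bA_1 \, x_2^N \bA_2 \cdots x_p^N \bA_p \right)
$$
where $N$ acts on the $K$--theory of each component by half its dimension. \\

\begin{corollary}
\label{cor:quiver}
Let $x = x_1 \cdots x_p$. The series $Z$ is obtained from:
$$
\prod_{k=1}^\infty (1-x^k)^{-24} \prod_{i=1}^p \prod_{j>i} \prod_{\sigma,\tau = \pm 1} \left(1 - x_{i+1} \cdots x_j \, e^{\frac {\sigma \nu_i + \tau \nu_j}2} \right)^{- \sigma \tau \chi \left( \frac r2 (\sigma l_i + \tau l_j) \right)}
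$$
by keeping the monomials in which the exponent of each $x_i$ is congruent modulo $r$ to half the dimension of $\CM^{(i)}$. \\
\end{corollary}

\begin{proof}
The congruences implement the projections in \eqref{eqn:ext}, so it is enough to compute the trace on all of $\BF$. Write $f_{i,k}$ for the classes $f_k$ attached to $\bA_i$. Move the annihilation part of each $\bA_i$ repeatedly around the trace. Passing the creation part of $\bA_j$, for $j>i$, produces the factor:
$$
\exp \left[ \sum_{k=1}^\infty \frac {(x_{i+1} \cdots x_j)^k}k \int_S f_{i,k} f_{j,k} \right]
$$
What remains is $\Tr_\BF(x^N) = \prod_k (1-x^k)^{-24}$. Finally, $\int_S e^{kl} \ep^2/\vs(k\ep)^2 = \chi(l)$ for all $k$ and $l$, so:
$$
\int_S f_{i,k} f_{j,k} = \sum_{\sigma,\tau = \pm 1} \sigma \tau \, e^{\frac {k(\sigma \nu_i + \tau \nu_j)}2} \chi \left( \tfrac r2 (\sigma l_i + \tau l_j) \right)
$$
Summing over $k$ gives the stated product.
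\end{proof}

\end{document}
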